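\documentclass{article}

\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{declaration}[theorem]{Declaration}

\newlist{parts}{enumerate}{1}
\setlist[parts]{label=(\alph*)}
\newlist{assume}{enumerate}{1}
\setlist[assume]{label=(\roman*)}
\newlist{steps}{enumerate}{1}
\setlist[steps]{label=\arabic*$^\circ$,leftmargin=*}

\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\MM}{\mathsf{MM}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\Ult}{\mathrm{Ult}}
\newcommand{\ran}{\mathrm{ran}}
\newcommand{\tc}{\mathrm{tc}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathfrak{N}}
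\newcommand{\Q}{\mathbb{Q}}
\newcommand{\rest}{\mathbin{\upharpoonright}}

\title{A Completeness Theorem for\\ Stationary Set Preserving Forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
Assume that there is a proper class of Woodin cardinals.
We show that a model of an infinitary propositional formula, of any size, can be added by a stationary set preserving poset if and only if the formula has models in stationary set preserving outer models closed under universally Baire operators.
The poset can be taken to be a part of the extender algebra.
The same completeness holds for all $\Sigma_2$ statements with arbitrary parameters.
It follows that $\MM^{++}$ is equivalent to its version in which forceability is replaced by truth in such outer models.
\end{abstract}
\tableofcontents

\section{Introduction}

If an infinitary propositional formula has a model in some outer model of $V$, then it has one in a generic extension of $V$.
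In this sense, forcing is a complete method for satisfying formulas.
We will be interested in whether it remains complete when stationary subsets of $\omega_1$ have to be preserved.

\begin{definition}
An infinitary propositional formula $\phi$ is \emph{ssp-consistent} iff some stationary set preserving (ssp) poset forces that $\phi$ has a model.
\qed
\end{definition}

This notion was isolated by Kasum and Veli\v ckovi\'c \cite{KV}, who characterized it by a game.
To get from an outer model to a poset, they gave a sufficient condition, AS-goodness, which abstracts the proof of Asper\'o and Schindler \cite{AS} that $\MM^{++}$ implies $(*)$.
That condition asks that models of $\phi$ can be extended along generic elementary embeddings of all of $V$.
We want a condition on outer models which is both necessary and sufficient.

Some closure has to be required of the outer models.
Class forcing can add a real $r$ such that no $L_\alpha[r]$ satisfies $\mathsf{ZF}$.\footnote{See \cite{David}.}
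For $\alpha<\omega_1^V$, this can be expressed by a formula, and if every set has a sharp, then no $\omega_1$-preserving poset adds a model of it.
The closure that we use is the following.

\begin{definition}\label{operator}
Suppose that $\mu$ is an infinite cardinal and that $g$ is $V$-generic for $\Col(\omega,\mu)$.
We work in $V[g]$.
\begin{parts}
\item An \emph{operator at $\mu$} is a function $F$ on $\HC$, with $F(y)\subseteq\tc(y)$ for all $y$, which is universally Baire in the codes\footnote{A real $x$ codes $y$ iff it gives a copy of $(\tc(\{y\}),\in)$ on $\omega$. We require that the set $B_F$ of all $(x,n)$, where $x$ codes some $y$ and $n$ stands for an element of $F(y)$, is universally Baire.} and \emph{symmetric}.
The latter means that $F$ has a name $\dot F\in V$ with $\dot F^{g'}=F$ for all finite modifications $g'$ of $g$.

\item An \emph{$F$-closed model} is a countable transitive $W\models\ZFC$ such that $\mu\in W$ and $F\rest y\in W$ for all $y\in W$.
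\qed
\end{parts}
\end{definition}

Symmetry allows $F$ to use parameters from $V$ of size $\mu$, but not their enumerations.
Thus, an $F$-closed model can still compute $\omega_1^V$ correctly.
We call a transitive model $W$ an \emph{ssp model} iff it contains $\mathcal P(\omega_1)^V$ and $\NS^V$, $\omega_1^W=\omega_1^V$, and every stationary subset of $\omega_1$ in $V$ is stationary in $W$.
Our main result reads as follows.

\begin{theorem}\label{main}
Suppose that there is a proper class of Woodin cardinals and that $\mu\geq 2^{\omega_1}$.
Then there is a Woodin cardinal $\delta$ such that for all infinitary propositional formulas $\phi$ of size at most $\mu$, the following are equivalent.
\begin{parts}
\item $\phi$ is ssp-consistent.

\item For every operator $F$ at $\mu$, some $F$-closed ssp model contains $\phi$ and a model for $\phi$.

\item A model for $\phi$ is added by an ssp poset which is the extender algebra at $\delta$ below a condition.
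In particular, this poset is $\delta$-c.c.\ and has size at most $\delta$.
\qed
\end{parts}
\end{theorem}

Hence, whenever $\phi$ is not ssp-consistent, there is a single operator which explains why.
Theorem \ref{main} is an instance of a result in which $\omega_1$ plays no special role.

\begin{theorem}\label{general}
Suppose that there is a proper class of Woodin cardinals and that $\mu$ is an infinite cardinal.
Then there is a Woodin cardinal $\delta$ such that for all $A\in H(\mu^+)$ and all first-order formulas $\chi$, the following are equivalent.
\begin{parts}
\item Some poset forces $\exists\alpha\,(V_\alpha\models\chi(A))$.

\item For every operator $F$ at $\mu$, some $F$-closed model contains $A$ and satisfies $\exists\alpha\,(V_\alpha\models\chi(A))$.

\item Some condition in an extender algebra at $\delta$ forces $\exists\alpha\,(V_\alpha\models\chi(A))$.
\qed
\end{parts}
\end{theorem}

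Clause (b) is modeled on the \emph{honest consistency} of Asper\'o and Schindler, on which the axiom $\MM^{*,++}$ is based.\footnote{See \cite[Section 2.3]{SY}.}
They use only the universally Baire functions of $V$, while our operators may depend on a parameter.
With this change, the honest form of $\MM^{++}$ turns out to be equivalent to $\MM^{++}$ (Corollary \ref{MM}).
We make no claim about $\MM^{*,++}$ as originally stated.

For $A=\emptyset$, Theorem \ref{general} is essentially Woodin's $\Omega$ Conjecture \cite{Woodin}, and the idea of deriving such a statement from the iterability of $V$ by a genericity iteration is also Woodin's.
What ssp forcing requires is the case of an uncountable parameter.
One cannot reduce it to the countable case by collapsing the parameter, as that destroys $\omega_1$.
We need an iteration strategy which does not depend on the collapse.
To get one, we prove as a tool the countable case of the branch hypotheses of Martin and Steel \cite{MS} for normal trees with extenders of inaccessible length.\footnote{Such trees are called \emph{nice} in \cite{Steel22}. The counterexamples of Woodin and of Neeman and Steel \cite{NS} lie outside this class.}
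Its proof builds on their technique of replacing the models of a tree by small hulls.

The paper is organized as follows.
\begin{description}
\item[Sec.\ \ref{sec:operators}] We show that generic extensions, and many other outer models, yield $F$-closed models.

\item[Sec.\ \ref{sec:trees}] We collect some facts about countable iteration trees.

\item[Sec.\ \ref{sec:generic}] We show that certain countable sequences are generic over the models of a tree, in a way that is inherited by hulls.

\item[Sec.\ \ref{sec:branches}] We use this to single out a branch of each countable tree.

\item[Sec.\ \ref{sec:completeness}] Here we define the operator and prove Theorem \ref{general}.

\item[Sec.\ \ref{sec:consequences}] We derive Theorem \ref{main} and some further consequences.
\end{description}


\section{Faithful Outer Models}
\label{sec:operators}

We start with the easy direction, which is not specific to set forcing.

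\begin{definition}
Suppose that $W\supseteq V$ is a transitive model of $\ZFC$ with the same ordinals and with a proper class of inaccessibles.
Then $W$ is \emph{faithful} iff the following holds for all $\mu,\theta$ and all $W$-generic $g\times l\subseteq\Col(\omega,\mu)\times\Col(\omega,\theta)$.
For every universally Baire set of $V[g]$, there are trees $T,U\in V[g]$ which project there to that set and its complement, and whose projections are still complementary in $W[g][l]$.
\qed
\end{definition}

If $V$ has a proper class of inaccessibles, then its set-generic extensions are faithful.

\begin{lemma}\label{easy}
Suppose that
\begin{assume}
\item $A\in H(\mu^+)^V$,
\item $W$ is a faithful outer model and $V_\alpha^W\models\chi(A)$.
\end{assume}
Then clause (b) of Theorem \ref{general} holds in $V$.
\end{lemma}
\begin{proof}\hfill
\begin{steps}
\item Let $\theta>\alpha,\mu$ be inaccessible in $W$, let $g\times l$ be as above, and let $F\in V[g]$ be an operator.
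Let $T,U$ be trees for $B_F$ given by faithfulness.

\item In $V[g]$, there are no $x,x',n$ and isomorphism $e$ between the structures coded by $x$ and $x'$ with $(x,n)\in p[T]$ and $(x',e(n))\in p[U]$.
By absoluteness of wellfoundedness, there are none in $W[g][l]$.
Thus, $p[T]$ codes a function $F^*$ on $\HC^{W[g][l]}$.
For the same reason, $F^*$ does not depend on the choice of the trees.

\item Fix a condition in $g\times l$ which forces the above about names for $F,T,U$.
Every extension of it belongs to a finite modification of $g\times l$.
Such a modification changes neither $V[g]$, nor $W[g][l]$, nor $F$, so it does not change $F^*$.
Hence, the condition decides $F^*\rest V^W_\theta$, and $V_\theta^W$ is $F^*$-closed.

\item There is a tree in $V[g]$ which searches for a countable model of $\ZFC$ containing $\mu$ and $A$ and satisfying $\exists\alpha\,(V_\alpha\models\chi(A))$, together with an embedding of its ordinals into $\theta$ and branches through $T$ and $U$ witnessing its closure.
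This tree has a branch in $W[g][l]$, so it has one in $V[g]$.
\qedhere
\end{steps}
\end{proof}


\section{Some Remarks on Iteration Trees}
\label{sec:trees}

\begin{declaration}
In Sections \ref{sec:trees}--\ref{sec:branches}, we assume that there is a proper class of inaccessible cardinals.
\qed
\end{declaration}

An extender $E$ with critical point $\kappa$ and length $\lambda$ is \emph{nice} iff $\lambda$ is inaccessible, $\kappa<\lambda<i_E(\kappa)$, and $V_\lambda\subseteq\Ult(V,E)$.

\begin{definition}
A \emph{tree} is an iteration tree $\T$, with wellfounded models $M_\alpha$, embeddings $i_{\alpha\beta}$, and order $<_\T$, such that
\begin{parts}
\item $E_\alpha$ is nice in $M_\alpha$, with critical point $\kappa_\alpha$ and length $\lambda_\alpha$,
\item $\lambda_\alpha>\delta_\alpha$, where $\delta_\alpha:=\sup_{\beta<\alpha}\lambda_\beta$ (and $\delta_0:=1$),
\item $M_{\alpha+1}=\Ult(M_{\alpha^*},E_\alpha)$, where $\alpha^*$ is the least $\beta$ with $\kappa_\alpha<\lambda_\beta$.
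\end{parts}
In a \emph{putative} tree, the last model may be an illfounded ultrapower.
\qed
\end{definition}

Recall that $M_\alpha$ and all later models have the same $V_{\lambda_\alpha}$, that $i_{\alpha\beta}$ is the identity on $V_{\delta_\alpha}^{M_\alpha}$, and that every element of $M_\alpha$ has the form $i_{0\alpha}(f)(a)$ with $a\in V_{\delta_\alpha}^{M_\alpha}$.

All our branches have limit order type.
A branch is \emph{maximal} iff it is not $[0,\eta)_\T$ for any node $\eta$.
A node $\gamma+1$ \emph{jumps over} $\zeta$ iff $\gamma^*<\zeta\leq\gamma$.
If $c\neq e$ are branches cofinal in the same ordinal, then they are eventually disjoint.
Since $c$ is closed, every large enough $\zeta\in e$ is then jumped over by a node of $c$.

\begin{lemma}\label{closure}
Suppose that $\T$ is a tree on $V$ of countable length $\ell$.
\begin{parts}
\item Every countable subset of $\lambda_\alpha$ is bounded in $\lambda_\alpha$.
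\item If $I\subseteq\mathcal P(\ell)$ and $h:I\to M_\alpha$, then $h$ is a union of countably many functions from $M_\alpha$.
\end{parts}
\end{lemma}
\begin{proof}
A countable subset of $M_\alpha$ is covered by $\{i_{0\alpha}(f_n)(a):n<\omega,\ a\in V^{M_\alpha}_{\delta_\alpha}\}$, for some sequence $(f_n)_n\in V$.
This set belongs to $M_\alpha$ and has size less than $\lambda_\alpha$ there, which gives (a).

We show (b) by induction.
For limit $\alpha$, we partition $I$ according to the least $\beta<_\T\alpha$ with $h(c)\in\ran(i_{\beta\alpha})$.
For $\alpha+1$, we write $h(c)=i_{\alpha^*,\alpha+1}(f_c)(a_c)$ with $a_c\in V^{M_\alpha}_{\lambda_\alpha}$.
We partition $I$ so that on each piece, $c\mapsto f_c$ is in $M_{\alpha^*}$ and $c\mapsto a_c$ is in $M_\alpha$.
The second function then belongs to $V^{M_\alpha}_{\lambda_\alpha}\subseteq M_{\alpha+1}$.
\end{proof}

By part (a), countable trees on $V$ are ``plus two'' in the sense of \cite{MS}.

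\begin{definition}\label{support}
Suppose that $\T$ is a countable putative tree on $V$.
A \emph{support} for $\T$ consists of an inaccessible $\theta$ above all the extenders of $\T$ and a countable elementary submodel $X$ of a large rank containing $\theta$ and $\T$.
\begin{parts}
\item We let $\pi_\alpha:\bar M_\alpha\to V_\theta^{M_\alpha}$ be the anti-collapse of $X\cap V_\theta^{M_\alpha}$, and $\pi:=\pi_0$.
The models $\bar M_\alpha$ form a putative tree $\bar\T$, whose objects we mark by bars.

\item The \emph{seed map} is $s:=\bigcup_\beta\pi_\beta\rest V_{\bar\lambda_\beta}^{\bar M_\beta}$.
For $f\in\bar M_0$ and $a\in V^{\bar M_\alpha}_{\bar\delta_\alpha}$, we have
\begin{equation}\label{seed}
\pi_\alpha(\bar\imath_{0\alpha}(f)(a))=i_{0\alpha}(\pi)(f)(s(a)).
\end{equation}

\item Working in $M_\alpha$, we let $\rho_\alpha$ be the least beth-fixed point above $\delta_\alpha$ and above the ranks of all members of $V_{\lambda_\alpha}$ of the form $i_{0\alpha}(\pi)(f)(a)$, where $f\in\bar M_0$ and $a\in V_{\delta_\alpha}$.

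\item A model of $\bar\T$, or the limit model of a branch, is \emph{realizable} iff it has an elementary embedding into $V_\theta$ whose composition with the iteration map is $\pi$.
\qed
\end{parts}
\end{definition}

We have $\rho_\alpha<\lambda_\alpha$ and $\ran(\pi_\alpha)\cap V_{\lambda_\alpha}\subseteq V_{\rho_\alpha}$.
In particular, $\kappa_\gamma+1<\rho_{\gamma^*}$.
Therefore, $E_\gamma$ can be applied to the collapse of any hull of $M_{\gamma^*}$ that includes $V_{\rho_{\gamma^*}}$.

We will repeatedly use the Shift Lemma.
Suppose that $k_0$ and $k_1$ are elementary embeddings of $N_0$ and $N_1$ into ranks of $M_{\gamma^*}$ and $M_\gamma$, that $k_1(\tilde E)=E_\gamma$, and that the models and the maps agree on $V_{\tilde\kappa+1}$.
Then $i_{\tilde E}(f)(a)\mapsto i_{E_\gamma}(k_0(f))(k_1(a))$ is an elementary embedding of $\Ult(N_0,\tilde E)$ into the corresponding rank of $M_{\gamma+1}$, and it agrees with $k_1$ on $V_{\tilde\lambda}$.

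\begin{theorem}[Martin--Steel \cite{MS}]\label{MS}
Suppose that $\pi:\bar M_0\to V_\theta$ is elementary, with $\bar M_0$ countable and transitive, and that $\bar\T$ is a countable putative plus two tree on $\bar M_0$.
Then either some maximal branch of $\bar\T$ is realizable, or $\bar\T$ has a last model and that model is realizable.
\qed
\end{theorem}

\begin{lemma}\label{witness}
Suppose that $\T$ is a countable putative tree on $V$, all of whose maximal branches are illfounded.
Then there is a support for which no maximal branch is realizable.
Moreover, $\T$ has a last model and that model is wellfounded.
\end{lemma}
\begin{proof}\hfill
\begin{steps}
\item For each maximal branch $c$, pick increasing $\alpha^c_n\in c$ and ordinals $\gamma^c_n$ with $\gamma^c_{n+1}<i_{\alpha^c_n\alpha^c_{n+1}}(\gamma^c_n)$.
For each $n$ and $\alpha$, apply Lemma \ref{closure} to the function $c\mapsto\gamma^c_n$ on $\{c:\alpha^c_n=\alpha\}$.
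Take a support, with $\theta$ large, which contains all the resulting pieces.

\item Suppose that $\sigma$ realizes a maximal branch $c$.
Let $h_n\in M_{\alpha^c_n}$ be a piece with $h_n(c)=\gamma^c_n$, and let $h_n'\in V$ be the $\sigma$-image of its copy in the limit model.
Let $I_n$ be the set of all $c'$ for which $h_{n+1}(c')<i_{\alpha^c_n\alpha^c_{n+1}}(h_n)(c')$.

\item The set $I_n$ is in $X$ and its rank is below all critical points, so $\sigma$ maps its collapse to $I_n$.
Since $c\in I_n$, we get $h'_{n+1}(c)<h'_n(c)$ for all $n$, a contradiction.

\item If $\T$ has an illfounded last model, we may assume that $X$ contains a witness to this.
The second assertion now follows from Theorem \ref{MS}.
\qedhere
\end{steps}
\end{proof}

The next lemma is a version of the bookkeeping in \cite{MS}.

\begin{lemma}\label{drops}
Suppose that $\T$ is a countable tree on $V$ of successor length, all of whose maximal branches are illfounded.
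Then there are a set $D$ of successor nodes and ordinals $\beta_\alpha$ satisfying the following.
\begin{parts}
\item Every $[0,\eta]_\T$ has a finite intersection with $D$.

\item For each limit node $\eta$, there are cofinally many successor nodes in $[0,\eta)_\T$, the \emph{markers of $\eta$}, such that every node below $\eta$ which jumps over one of them is in $D$.

\item If $\alpha<_\T\gamma$, then $\beta_\gamma\leq i_{\alpha\gamma}(\beta_\alpha)$, with equality if and only if $(\alpha,\gamma]_\T\cap D=\emptyset$.
\end{parts}
\end{lemma}
\begin{proof}\hfill
\begin{steps}
\item Enumerate the limit nodes as $\eta_0,\eta_1,\dots$.
If $\eta_n\notin[0,\eta_m]_\T$, then $[0,\eta_m]_\T\cap\eta_n$ is bounded in $\eta_n$.
Choose the markers of $\eta_n$ as a cofinal $\omega$-sequence above all these bounds for $m<n$.
Let $D$ be the least set satisfying (b).

\item The markers of $\eta_n$ put no node of $[0,\eta_m]_\T$ into $D$ if $n>m$ or $\eta_n\in[0,\eta_m]_\T$, and only finitely many otherwise.
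This gives (a).
It follows that a branch which meets $D$ infinitely often is maximal.

\item Take a support as in Lemma \ref{witness}.
For $\gamma\in D\cup\{0\}$, choose finite $K_\gamma\subseteq\bar M_\gamma$ which increase along the iteration maps and exhaust the limit model of every branch meeting $D$ infinitely often.
For example, if $\gamma$ has $n$ predecessors in $D\cup\{0\}$, take the images of the first $n$ elements of each of their models, in fixed enumerations.

\item Consider pairs $(\gamma,\sigma)$, where $\sigma:K_\gamma\to V_\theta$ and $\sigma\cup(\pi\circ\bar\imath_{0\gamma}^{\,-1})$ is a partial elementary map.
Put $(\gamma',\sigma')\prec(\gamma,\sigma)$ iff $\gamma<_\T\gamma'$ and $\sigma\subseteq\sigma'\circ\bar\imath_{\gamma\gamma'}$.
An infinite descending sequence would realize a maximal branch, so $\prec$ is wellfounded.

\item For $\gamma\in D\cup\{0\}$, let $\beta_\gamma$ be the rank of $(\gamma,\pi_\gamma\rest K_\gamma)$ in $i_{0\gamma}(\prec)$.
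For any other $\alpha$, let $\beta_\alpha:=i_{\gamma\alpha}(\beta_\gamma)$, where $\gamma$ is the last node of $D\cup\{0\}$ in $[0,\alpha]_\T$.
Then (c) holds, since $\pi_{\gamma'}\circ\bar\imath_{\gamma\gamma'}=i_{\gamma\gamma'}\circ\pi_\gamma$.
\qedhere
\end{steps}
\end{proof}


\section{Generic Sequences}
\label{sec:generic}

Once a tree has passed a limit stage, its models are no longer closed under $\omega$-sequences.
The following proposition is our substitute for that closure.

\begin{proposition}\label{generic}
Suppose that
\begin{assume}
\item $\T$ is a countable tree on $V$ whose last node $\upsilon$ is a successor ordinal,
\item all maximal branches of $\T$ are illfounded,
\item $z:\omega\to V_{\delta_\upsilon}^{M_\upsilon}$.
\end{assume}
Then there are a countable $Y\subseteq V_{\delta_\upsilon}^{M_\upsilon}$ and an $M_\upsilon$-generic filter $G$, for a poset in $V_{\delta_\upsilon}^{M_\upsilon}$, with the following property.
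If $\iota>\delta_\upsilon$ is inaccessible in $M_\upsilon$, $N$ is transitive, and $k:N\to V_\iota^{M_\upsilon}$ is elementary with $\HC\cup Y\subseteq\ran(k)$, then $k$ extends to an elementary embedding
$$N[k^{-1}[G]]\longrightarrow V_\iota^{M_\upsilon}[G]$$
which has $z$ in its range.
\end{proposition}
\begin{proof}\hfill
\begin{steps}
\item Let $D$ and $(\beta_\alpha)_\alpha$ be as in Lemma \ref{drops}.
Take a support containing them and $z$, with $\theta$ above all $\beta_\alpha$.
For $l<\theta$, let $\iota_l$ be the $l$-th inaccessible above $\theta$, and let
$$\N_l:=(V_{\iota_l},\in,<,\theta,\pi),$$
where $<$ is the restriction of a fixed wellordering.
We write $\N^\alpha_l$ for the $l$-th term of the image of this sequence under $i_{0\alpha}$.

\item For $\alpha<\upsilon$, let $a_\alpha:=\omega_1\cdot\beta_\alpha+\omega\cdot\alpha$.
Let $w_\alpha$ be the transitive collapse of the Skolem hull of $V^{M_\alpha}_{\rho_\alpha}$ in $\N^\alpha_{a_\alpha+2}$, and let $\sigma_\alpha$ be the anti-collapse.
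We have $w_\alpha\in V^{M_\alpha}_{\lambda_\alpha}$.
We put
$$d_\alpha:=(w_\gamma:\gamma<\alpha),\qquad P_\alpha:=\HC\cup\{w_\gamma:\gamma<\alpha\}.$$

\item\label{read} When the value of \eqref{seed} lies in $V_{\lambda_\alpha}$, it can be computed inside $w_\alpha$.
By induction, each value of $s$ in $V_{\lambda_\alpha}$ is definable from finitely many members of $P_{\alpha+1}$.
In particular, so is $\delta_\alpha$.
Moreover, $s\rest V_{\bar\delta_\alpha}$ is obtained from $d_\alpha$ and $\bar\T$ by an absolute recursion.

\item We use propositional formulas built by $\neg$ and $\bigvee$ from the letters ``$\dot d(\gamma)=y$''.
Let $L_\alpha\in M_\alpha$ consist of the formulas of hereditary size at most $|V_{\delta_\alpha}|$ in the letters with $\gamma<\alpha$ and $y\in V_{\delta_\alpha}$.
We will show by induction on $0<\alpha<\upsilon$ that the following holds.
\begin{quote}
$(\mathrm A_\alpha)$ If $\Phi\in M_\alpha$ is a subset of $L_\alpha$ with a member true of $d_\alpha$, then some such member is definable in $\N^\alpha_{a_\alpha+1}$ from $\Phi$ and finitely many elements of $P_\alpha$.
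\end{quote}

\item\label{buk} \textbf{Claim.} Suppose that $\alpha=0$ or that $(\mathrm A_\alpha)$ holds, and let $\zeta:=\alpha+1$.
Then there is an $M_\zeta$-generic $G_\zeta$, for a poset in $V_{\delta_\zeta}^{M_\zeta}$, with the following property.
If $H$ is elementary in an inaccessible rank $R$ of $M_\zeta$ above $\delta_\zeta$ and $P_\zeta\subseteq H$, then
$$d_\zeta\in H[G_\zeta]\prec R[G_\zeta]\quad\text{and}\quad H[G_\zeta]\cap R=H.$$

\emph{Proof.} For $\alpha=0$, the trivial poset works.
Otherwise, we follow Bukovsk\'y \cite{Buk}.
Work in $M_\alpha$.
Let $h(\Phi,u)$, for $\Phi\subseteq L_\alpha$ and $u\in V_{\delta_\alpha}$, be the value at $\Phi$ of the Skolem term of $\N^\alpha_{a_\alpha+1}$ whose index and parameters are coded by $u$, if this value is in $\Phi$.
Let $\Phi^*$ be the set of all $h(\Phi,u)$, so that $\bigvee\Phi^*\in L_\alpha$.
Let $\Gamma$ be the set of all implications $\bigvee\Phi\to\bigvee\Phi^*$.
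Let $\Q$ consist of the members of $L_\alpha$ consistent with $\Gamma$, ordered by implication modulo $\Gamma$.

By $(\mathrm A_\alpha)$, $d_\alpha$ satisfies $\Gamma$, so the formulas of $L_\alpha$ true of $d_\alpha$ form a filter $G_\zeta$ in $\Q$.
If $\Phi$ is dense in $\Q$, then $\neg\bigvee\Phi^*$ is incompatible with every member of $\Phi$, so it is inconsistent with $\Gamma$.
Hence, $G_\zeta$ meets $\Phi$.
By $(\mathrm A_\alpha)$ again, it does so at some $h(\Phi,u)$ with $u$ a tuple from $P_\alpha$.

The objects $\Q$ and $h$ have rank below $\rho_\alpha$ and are definable in $\N^\alpha_{a_\alpha+2}$ from $\alpha$ and $\delta_\alpha$.
They are therefore definable in $w_\alpha$ from these parameters, and by \ref{read} they belong to $H$.
The models $M_\alpha$ and $M_\zeta$ have the same subsets of $\Q$.
Thus, $G_\zeta$ is $M_\zeta$-generic and meets every dense set from $H$ inside $H$.
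Finally, $d_\zeta$ is read off from $G_\zeta$ and $w_\alpha$.
\hfill$\dashv$

\item The claim gives $(\mathrm A_{\alpha+1})$, by taking for $H$ the Skolem hull of $\{\Phi\}\cup P_{\alpha+1}$.
For $\alpha+1=\upsilon$, it gives the proposition, with $Y:=\ran(d_\upsilon)$ and $G:=G_\upsilon$.
Indeed, $z$ is the composition of $s$ with a member of $\HC$.
It remains to show $(\mathrm A_\eta)$ for a limit $\eta$, assuming the claim for all successors $\zeta<\eta$.

\item From now on, $\zeta$ and $\zeta'$ range over the markers of $\eta$ that lie above $[0,\eta)_\T\cap D$.
Let $l_\zeta:=\omega_1\cdot\beta_\zeta+\omega\cdot\eta$.
We have $i_{\zeta\zeta'}(l_\zeta)=l_{\zeta'}$ and $i_{\zeta\eta}(l_\zeta)=a_\eta$.

\item\label{copy} The model $M_\zeta[G_\zeta]$ can simulate $\T$ from $\zeta$ to $\eta$ as follows.
Start with $N_\zeta:=\N^\zeta_{l_\zeta}$ and with $\tilde w_\gamma:=w_\gamma$ for $\gamma<\zeta$.
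Given $N_\gamma$, read a seed map from the earlier $\tilde w$'s as in \ref{read}, and evaluate \eqref{seed} in $N_\gamma$ to get $\tau_\gamma:\bar M_\gamma\to N_\gamma$.
Let $\tilde E_\gamma:=\tau_\gamma(\bar E_\gamma)$.
Define $\tilde w_\gamma$ in $N_\gamma$ in the way $w_\gamma$ was defined, using the $\tau_\gamma$-images of $\bar\beta_\gamma,\bar\delta_\gamma,\bar\lambda_\gamma$.
Put
$$N_{\gamma+1}:=\begin{cases}\Ult(\tilde w_{\gamma^*},\tilde E_\gamma), & \gamma+1\in D,\\ \Ult(N_{\gamma^*},\tilde E_\gamma), & \text{otherwise.}\end{cases}$$
In the second case $\gamma^*\geq\zeta$, since $\zeta$ is a marker.
At a limit $\gamma\leq\eta$, take the direct limit along a tail of $[0,\gamma)_\T$ which misses $D$.

\item\label{embed} To see that this is well defined, we construct along with it elementary maps $k_\gamma:N_\gamma\to\N^\gamma_{m_\gamma}$ such that $m_\gamma\geq\omega_1\cdot\beta_\gamma+\omega\cdot\eta$ and $k_\gamma\circ\tau_\gamma=\pi_\gamma$.
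For $\gamma<\eta$, it follows that $m_\gamma>a_\gamma+2$, so $\tilde w_\gamma$ exists and $k_\gamma(\tilde w_\gamma)=w_\gamma$.
We start with the identity, take direct limits at limits, and use the Shift Lemma at successors.
If $\gamma+1\in D$, we apply that lemma to $k_\gamma$ and $\sigma_{\gamma^*}\circ k_{\gamma^*}\rest\tilde w_{\gamma^*}$, reading $k_{\gamma^*}$ as the identity when $\gamma^*<\zeta$.
In this case, $m_{\gamma+1}$ is the image of $a_{\gamma^*}+2$, which is at least $\omega_1\cdot(\beta_{\gamma+1}+1)$ by Lemma \ref{drops}(c).

Along $[\zeta,\eta]_\T$, the maps $k_\gamma$ commute with the iteration maps $\tilde\imath$ and $i$.
We can also run the construction starting from $\N^\zeta_{l_\zeta+1}$.
This extends $k_{\zeta'}$ to an elementary map $k^+_{\zeta'}$ into $\N^{\zeta'}_{l_{\zeta'}+1}$, whose range includes $P_{\zeta'}$.

\item For a formula $\psi\in N_\zeta$ in letters with $\gamma<\eta$, let $\Val_\zeta(\psi)$ be the truth value of $\tilde\imath_{\zeta\eta}(\psi)$ under $\tilde d:=(\tilde w_\gamma:\gamma<\eta)$.
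It is computed by an absolute recursion from $\psi$, $N_\zeta$, $d_\zeta$, and a parameter in $\HC$.

\item\label{coherent} \textbf{Claim.} If $\zeta<\zeta'$ and $\psi\in N_{\zeta'}$, then the truth value of $\tilde\imath_{\zeta'\eta}(\psi)$ under $\tilde d$ is $\Val_{\zeta'}(k_{\zeta'}(\psi))$.

\emph{Proof.} All nodes below $\eta$ that jump over $\zeta'$ are in $D$.
Hence, the part of the construction above $\zeta'$ is just the construction of \ref{copy} started from $N_{\zeta'}$ and $\tilde d\rest\zeta'$.
By Claim \ref{buk}, $k^+_{\zeta'}$ extends elementarily to the generic extensions.
The extension maps $N_{\zeta'}$ to $\N^{\zeta'}_{l_{\zeta'}}$ and $\tilde d\rest\zeta'$ to $d_{\zeta'}$.
\hfill$\dashv$

\item In particular, $\Val_{\zeta'}\circ i_{\zeta\zeta'}=\Val_\zeta$.
We may thus define $\Val$ on the formulas of $\N^\eta_0$ by $\Val(i_{\zeta\eta}(\psi)):=\Val_\zeta(\psi)$.
We check that $\Val$ is the truth under $d_\eta$.
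It is correct on ``$\dot d(\gamma)=y$'', since for $\zeta>\gamma$ we have $\tilde w_\gamma=w_\gamma$, and both $\tilde\imath_{\zeta\eta}$ and $i_{\zeta\eta}$ fix $w_\gamma$.
It respects negation.
If a member of $\Phi$ has value $1$, then so does $\bigvee\Phi$.

\item Conversely, suppose that $\Phi=i_{\zeta\eta}(\Phi_\zeta)$ and $\Val(\bigvee\Phi)=1$.
Some member of $\tilde\imath_{\zeta\eta}(\Phi_\zeta)$ is true of $\tilde d$, and it comes from some $N_{\zeta'}$.
By Claim \ref{coherent}, some $\psi\in i_{\zeta\zeta'}(\Phi_\zeta)$ satisfies $\Val_{\zeta'}(\psi)=1$.
By Claim \ref{buk}, we can find such a $\psi$ in the Skolem hull of $\{i_{\zeta\zeta'}(\Phi_\zeta)\}\cup P_{\zeta'}$ in $\N^{\zeta'}_{l_{\zeta'}+1}$.

\item Since $i_{\zeta'\eta}$ fixes $P_{\zeta'}$ pointwise, $i_{\zeta'\eta}(\psi)$ is a member of $\Phi$ of value $1$ which is definable in $\N^\eta_{a_\eta+1}$ from $\Phi$ and elements of $P_\eta$.
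This shows both that $\Val$ is the truth under $d_\eta$ and that $(\mathrm A_\eta)$ holds.
\qedhere
\end{steps}
\end{proof}


\section{Choosing a Branch}
\label{sec:branches}

Given a cofinal branch $e$, we will try to simulate the tree forever, passing to a hull of a lower rank whenever a node jumps over one of certain fixed points of $e$.
If we succeed, then all other cofinal branches are illfounded.
If we fail, then the ordinals that measure the failure descend along $e$.

\begin{proposition}\label{unique}
Suppose that
\begin{assume}
\item $\T$ is a tree on $V$ of countable limit length,
\item all non-cofinal maximal branches of $\T$ are illfounded,
\item $e$ is a cofinal wellfounded branch.
\end{assume}
Then all other cofinal branches are illfounded.
\end{proposition}
\begin{proof}\hfill
\begin{steps}
\item Fix a support and a cofinal sequence $0=\zeta_0<\zeta_1<\cdots$ in $e$, with $\zeta_n$ a successor for $n>0$.
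All models below carry constants for $\theta$ and $\pi$.
A \emph{level} of a model $N$ is a rank $V^N_\iota\in N$, where $\iota>\theta^N$ is inaccessible in $N$.
Working in $N$, let $S(N,\rho)$ be the set of the transitive collapses of all elementary submodels of levels that include $V_\rho$ and have size $|V_\rho|$.

\item The set $S(V_\iota^{M_\alpha},\rho_\alpha)$ belongs to $V^{M_\alpha}_{\lambda_\alpha}$ and increases with $\iota$.
Fix an inaccessible $\iota$ at which it has reached its final value $S_\alpha$ for all $\alpha$, and fix an inaccessible $\iota'>\iota$.
All iteration maps fix $\iota$ and $\iota'$.

\item A \emph{position} at stage $n$ is a triple $(N,s',(S'_\alpha:\alpha<\zeta_n))$, where $s'$ maps the $V_{\bar\delta_{\zeta_n}}$ of $\bar M_{\zeta_n}$ into $N$ and $S'_\alpha\in N$.
The \emph{true position} is
$$p_n:=(V_\iota^{M_{\zeta_n}},\ s\rest V_{\bar\delta_{\zeta_n}},\ (S_\alpha:\alpha<\zeta_n)).$$

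\item A \emph{move} from a position is made as follows.
Choose $w_\alpha\in S'_\alpha$ for all $\alpha<\zeta_n$, and let $N_{\zeta_n}:=N$.
For $\zeta_n\leq\gamma<\zeta_{n+1}$, define $\tau_\gamma:\bar M_\gamma\to N_\gamma$ by evaluating \eqref{seed} in $N_\gamma$ with the seeds obtained so far, and add $\tau_\gamma\rest V_{\bar\lambda_\gamma}$ to the seed map.
Let $N_{\gamma+1}$ be the ultrapower by $\tau_\gamma(\bar E_\gamma)$ of $w_{\gamma^*}$ if $\gamma^*<\zeta_n$, and of $N_{\gamma^*}$ otherwise.
Take direct limits at limits.

The new position consists of $N_{\zeta_{n+1}}$, the extended seed map, the old sets $S'_\alpha$, and the sets $S(N_\gamma,\tilde\rho_\gamma)$ for $\zeta_n\leq\gamma<\zeta_{n+1}$.
Here, $\tilde\rho_\gamma$ is defined in $N_\gamma$ as in Definition \ref{support}.
A \emph{play} is a sequence of moves, and we allow plays in generic extensions of $V$.

\item\label{play} In any play from a true position, the Shift Lemma yields elementary maps $k_\gamma:N_\gamma\to V_{\iota_\gamma}^{M_\gamma}$ with $k_\gamma\circ\tau_\gamma=\pi_\gamma$.
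For the nodes at or below the initial stage, we take $N_\gamma:=V_\iota^{M_\gamma}$ and the identity.
When a move uses $w_{\gamma^*}$, we compose $k_{\gamma^*}$ with an anti-collapse of $w_{\gamma^*}$ into a level of $N_{\gamma^*}$.
We get
$$\iota_{\gamma+1}\leq i_{\gamma^*,\gamma+1}(\iota_{\gamma^*}),$$
strictly so whenever $\gamma+1$ jumps over some $\zeta_m$.
At limits, $\iota_\gamma$ is the eventual image of the earlier ordinals on $[0,\gamma)_\T$.
In particular, all models of the play are wellfounded.

\item A cofinal branch other than $e$ jumps over almost all $\zeta_m$.
By \ref{play}, it suffices to show that there is an infinite play from $p_0$.

\item\label{rank} Let us code positions by reals in a collapse extension, without insisting that the structures be wellfounded.
The relation given by a move is then $\Sigma^1_1$.
Therefore, ``there is an infinite play from $p$'' is $\Sigma^1_1$ in a code for $p$.
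If it fails, then the tree of plays from $p$ has an ordinal rank $r(p)$, by boundedness.
The statement $r(p)\geq\gamma$ is also $\Sigma^1_1$ in codes for $p$ and $\gamma$, since it says that positions can be suitably assigned to the finite descending sequences below $\gamma$.
Hence, every transitive model of $\ZFC$ containing $p$ correctly decides, in its collapse extensions, whether there is an infinite play from $p$.
If there is none, it computes $r(p)$.

\item\label{step} \textbf{Claim.} For each $n$, there are a position $\tilde p$ obtained from $p_n$ by one move, a transitive $N$, and elementary maps
$$V_{\iota'}^{M_{\zeta_n}}\xrightarrow{\ \tilde\imath\ }N\xrightarrow{\ k\ }V_{\iota'}^{M_{\zeta_{n+1}}}$$
such that $k\circ\tilde\imath$ is the iteration map, and such that $k$ extends to an elementary map between generic extensions which sends $\tilde p$ to $p_{n+1}$.

\emph{Proof.} Let $z$ enumerate the values of the last two coordinates of $p_{n+1}$.
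Apply Proposition \ref{generic} to $z$ and $\T\rest(\zeta_{n+1}+1)$ to obtain $Y$.
Take a second support, with the same $\theta$, which includes $X\cup Y$, and denote its maps by $\pi^+_\alpha$.

For $\alpha<\zeta_n$, pick in $M_\alpha$ an elementary submodel $H_\alpha$ of $V_\iota^{M_\alpha}$ of size $|V_{\rho_\alpha}|$ which includes $V_{\rho_\alpha}\cup\{i_{0\alpha}(\pi^+)\}$.
By \eqref{seed} for $\pi^+$, we have $\ran(\pi^+_\alpha)\subseteq H_\alpha$.
The collapse $w_\alpha$ of $H_\alpha$ belongs to $S(V_{\iota'}^{M_\alpha},\rho_\alpha)$, which is $S_\alpha$ by the choice of $\iota$.
Let $\tilde p$ be the result of the move given by these $w_\alpha$.

We now form the maps $k_\gamma$ using the anti-collapses onto $H_\alpha$, so that each $k_\gamma$ is elementary into $V_\iota^{M_\gamma}$.
It follows that $k_\gamma(S(N_\gamma,\tilde\rho_\gamma))=S_\gamma$.
By induction on $\gamma$, we also have $\ran(\pi^+_\gamma)\subseteq\ran(k_\gamma)$.
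Applying the same extenders to $V_{\iota'}^{M_{\zeta_n}}$ in place of $V_{\iota}^{M_{\zeta_n}}$ gives $N$, $\tilde\imath$, and $k\supseteq k_{\zeta_{n+1}}$.
We have $\HC\cup Y\subseteq\ran(k)$, and $k$ maps the entries of $\tilde p$ to those of $p_{n+1}$.
Proposition \ref{generic} provides the extension.
\hfill$\dashv$

\item Suppose that there is no infinite play from $p_n$.
Then there is none from $\tilde p$, and $r(\tilde p)<r(p_n)\leq\tilde\imath(r(p_n))$.
By \ref{rank} and Claim \ref{step}, there is no infinite play from $p_{n+1}$, and
$$r(p_{n+1})=k(r(\tilde p))<k(\tilde\imath(r(p_n)))=i_{\zeta_n\zeta_{n+1}}(r(p_n)).$$
Since $e$ is wellfounded, there must be an infinite play from $p_0$.
\qedhere
\end{steps}
\end{proof}

\begin{corollary}\label{branch}
Suppose that $\T$ is a countable tree on $V$.
\begin{parts}
\item All non-cofinal maximal branches of $\T$ are illfounded.
\item If $\T$ has limit length, then it has exactly one cofinal wellfounded branch.
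\item Every putative tree which extends $\T$ by one ultrapower is a tree.
\end{parts}
\end{corollary}
\begin{proof}
Part (a) follows by induction on limit nodes $\eta$, applying Proposition \ref{unique} to $\T\rest\eta$ and $[0,\eta)_\T$.
The same proposition gives the uniqueness in (b).
The existence in (b), as well as part (c), follows from (a) and Lemma \ref{witness}.
\end{proof}


\section{Completeness}
\label{sec:completeness}

\begin{declaration}
Suppose that
\begin{assume}
\item there is a proper class of Woodin cardinals,
\item $\mu$ is an infinite cardinal, $A\in H(\mu^+)$, and $g$ is $V$-generic for $\Col(\omega,\mu)$,
\item $\kappa>\mu$ is the least cardinal such that in $V[g]$, all $\kappa$-universally Baire sets of reals are universally Baire,\footnote{It exists by Replacement, and it does not depend on $g$ by homogeneity.}
\item $\delta$ is the least Woodin cardinal above $\kappa$, and $\theta>\delta$ is inaccessible,
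\item $j:M\to V_\theta$ is an elementary embedding in $V$, where $M$ is transitive of size $\mu$ and $\tc(\{A\})\cup(\mu+1)\cup\{\kappa,\delta\}\subseteq\ran(j)$.
\qed
\end{assume}
\end{declaration}

We consider the trees on $M$ which are countable in $V[g]$ and whose critical points lie above $j^{-1}(\kappa)$.
Such a tree is copied by $j$ to a tree on $V$.
By the L\'evy--Solovay theorem for extenders, the copy induces a tree on $V[g]$, with models $M_\alpha[g]$.
We can therefore apply Corollary \ref{branch} in $V[g]$ to define an iteration strategy $\Sigma$ for $M$: it picks the unique cofinal branch whose copy is wellfounded.

\begin{definition}
Fix in $V$ a subset of $\mu$ coding $M$, and let $F(\mu)$ be this set.
If $\T$ is a tree of limit length according to $\Sigma$, let $F(\T):=\Sigma(\T)$.
For all other $y\in\HC^{V[g]}$, let $F(y):=\emptyset$.
\qed
\end{definition}

We will use the following criterion.\footnote{See \cite{FMW} and \cite[Lemma 4.1]{Steel09}.}
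Let $B$ be a set of reals, let $\theta'>\kappa$ be inaccessible, and let $p\in V_{\theta'}$.
Suppose that some formula defines $B\cap H[h]$ over $H[h]$ from the preimage of $p$, whenever $H$ is the collapse of a countable elementary submodel of $V_{\theta'}$ containing $p$ and $\kappa$, and $h$ is $H$-generic for the preimage of $\Col(\omega,\kappa)$.
Then $B$ is $\kappa$-universally Baire.

\begin{proposition}\label{isoperator}
$F$ is an operator at $\mu$.
\end{proposition}
\begin{proof}\hfill
\begin{steps}
\item The definition of $F$ mentions only $V$, $V[g]$, and parameters from $V$, so $F$ is symmetric.
By the choice of $\kappa$, it remains to verify the criterion for $B_F$ in $V[g]$.

\item Let $\theta'>\theta$ be Woodin, let $k:H\to V_{\theta'}[g]$ be the anti-collapse of a countable hull containing all the parameters, and let $h$ be as in the criterion.
The model $H[h]$ has a proper class of inaccessibles.
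It defines a strategy $\Sigma'$ for $M$ by copying with $k^{-1}(j)$.
It suffices to show that $\Sigma'\subseteq\Sigma$.

\item Let $\T\in H[h]$ be a tree of successor length according to $\Sigma'$.
By Corollary \ref{branch} and Lemma \ref{drops}, applied in $H[h]$ to the copy of $\T$, we obtain $D$, the markers, and the ordinals $\beta_\alpha$.

\item We show by induction on limit nodes $\eta$ that $\Sigma(\T\rest\eta)=[0,\eta)_\T$.
The map $k$ induces embeddings from the models of the copy on $H$ into those of the copy on $V[g]$, and these commute with the iteration maps.
Any other cofinal branch $c\in V[g]$ of $\T\rest\eta$ jumps over almost all markers of $\eta$, so it meets $D$ infinitely often.
The images of the ordinals $\beta_\alpha$ then witness that the copy of $c$ on $V[g]$ is illfounded.
Since some cofinal branch has a wellfounded copy, it must be $[0,\eta)_\T$.
\qedhere
\end{steps}
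\end{proof}

Let us recall Woodin's extender algebra.\footnote{See \cite{Farah}. We include the arguments, since they have to be run inside an $F$-closed model and have to produce trees in our sense.}
Suppose that $\nu\leq\kappa'<\delta$, and consider formulas in the letters ``$\xi\in\dot a$'', for $\xi<\nu$.
A nice extender $E\in V_\delta$ with critical point $\kappa_E>\kappa'$ and length $\lambda_E$ induces the \emph{axioms}
$$\psi\to\bigvee\Phi,\qquad\text{for }\Phi\subseteq V_{\kappa_E}\text{ a set of formulas and }\psi\in i_E(\Phi)\cap V_{\lambda_E}.$$
The \emph{extender algebra at $\delta$} consists of the formulas in $V_\delta$ that are consistent with the axioms, ordered by implication modulo them.

If $\Psi$ were an antichain of size $\delta$, then by Woodinness there would be $E$ and $\psi\in\Psi\setminus V_{\kappa_E}$ such that $\psi\to\bigvee(\Psi\cap V_{\kappa_E})$ is an axiom, which is absurd.
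Thus, the algebra is $\delta$-c.c., and the disjunction of any maximal antichain follows from the axioms.
Consequently, any $a\subseteq\nu$ in an outer model which satisfies the axioms is generic.

\begin{proposition}\label{iteration}
Suppose that $W$ is an $F$-closed model and that $\alpha\in W$ is an ordinal.
Then there are a $\Sigma$-iterate $N\in W$ of $M$ and a filter $G\in W$, generic over $N$ for an extender algebra at the image of $j^{-1}(\delta)$, such that
$$V_\alpha^{N[G]}=V_\alpha^W.$$
\end{proposition}
\begin{proof}\hfill
\begin{steps}
\item We work in $W$, which contains $M$.
Let $\nu\geq\mu,\alpha$ be a cardinal and let $a\subseteq\nu$ code $V_\alpha$.
We build a tree on $M$ of length at most $\nu^++1$.
At limit stages we follow $\Sigma$, which is possible since $F\rest y\in W$ for all $y\in W$.

\item In the first $\nu$ steps, we iterate linearly a fixed nice extender between $j^{-1}(\kappa)$ and $j^{-1}(\delta)$ and its images.
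Then $\nu\leq\delta_\nu<i_{0\nu}(j^{-1}(\delta))$.
From now on, we consider the axioms for $\nu$ and $\kappa':=\delta_\nu$.
At a stage $\gamma\geq\nu$, we stop if $a$ satisfies all axioms of $M_\gamma$.
Otherwise, among the extenders $E$ inducing an axiom false of $a$, we choose $E_\gamma$ with the least $i_E(\lambda_E)$.

\item We check that $\lambda_{\gamma'}>\delta_{\gamma'}$ for $\gamma'>\nu$.
Suppose that $E\in M_{\gamma'}$ induces a false axiom and that $\lambda_E\leq\delta_{\gamma'}$.
Shortening $E$ if $\gamma'$ is a limit, we may assume that $\lambda_E\leq\lambda_\gamma$ for some $\gamma\in[\nu,\gamma')$.
By the agreement between the models, $E\in\Ult(M_\gamma,E_\gamma)$.
Hence, $E$ induces the same axiom in $M_\gamma$, and
$$i_E(\lambda_E)<i_{E_\gamma}(\kappa_\gamma)<i_{E_\gamma}(\lambda_\gamma).$$
This contradicts the choice of $E_\gamma$.

\item Suppose that the construction reaches $M_{\nu^+}$.
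Take a hull of a large rank which has size $\nu$, includes $\nu+1$, and contains $a$ and the tree.
Let $k$ be its anti-collapse and let $\xi$ be the critical point of $k$.
As usual, $\xi<_\T\nu^+$ and $k\rest M_\xi=i_{\xi\nu^+}$.
Let $\gamma+1$ be the successor of $\xi$ on this branch, so that $\kappa_\gamma=\xi$.

\item Let $\psi\to\bigvee\Phi$ be a false axiom induced by $E_\gamma$.
Then $\Phi\in M_\xi$ and $\psi\in i_{\xi\nu^+}(\Phi)=k(\Phi)$, so $a$ satisfies $\bigvee k(\Phi)$.
Since $k(a)=a$, it also satisfies $\bigvee\Phi$, a contradiction.

\item Thus, the construction stops at some model $N$, and $a$ determines an $N$-generic filter $G\in W$.
We have $N[G]\subseteq W$, and $N[G]$ contains a code for $V_\alpha^W$.
\qedhere
\end{steps}
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
The cardinal $\delta$ depends only on $\mu$.
Clause (c) trivially implies (a), and (a) implies (b) by Lemma \ref{easy}.
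Assume (b).
By Proposition \ref{isoperator}, there is an $F$-closed $W$ with $V_\alpha^W\models\chi(A)$ for some $\alpha$.
Let $N$ and $G$ be as in Proposition \ref{iteration}.
Both $j$ and the iteration map fix $A$.
By the forcing theorem, $N$ satisfies clause (c) for $A$ and its version of $\delta$.
By elementarity, so do $M$ and $V_\theta$, and therefore so does $V$.
\end{proof}


\section{Some Consequences}
\label{sec:consequences}

\begin{declaration}
We assume that there is a proper class of Woodin cardinals.
\qed
\end{declaration}

\begin{proof}[Proof of Theorem \ref{main}]
Let $A:=(\phi,\omega_1,\mathcal P(\omega_1),\NS)$.
Let $\chi(A)$ say that the first coordinate has a model, that the second one is uncountable, and that all sets in the third one but not in the fourth one are stationary.
We also let it say that the universe has limit height, so that $\chi(A)$ holds in some rank if and only if it is true.
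The three clauses of Theorem \ref{general} are now the three clauses of Theorem \ref{main}.
\end{proof}

The proof works for any preservation requirement that can be verified in a rank.
In particular, it is not confined to $\omega_1$.

\begin{corollary}
Suppose that $\lambda$ is a regular uncountable cardinal, that $\mu\geq 2^\lambda$, and that $\phi$ has size at most $\mu$.
Consider any combination of the following requirements:
\begin{assume}
\item all cardinals and cofinalities up to $\lambda$ are preserved,
\item all stationary subsets of $\lambda$ are preserved,
\item no bounded subsets of $\lambda$ are added.
\end{assume}
Then a model for $\phi$ can be added by a poset meeting these requirements if and only if for every operator $F$ at $\mu$, some $F$-closed model meets them and contains $H(\lambda^+)^V$, $\phi$, and a model for $\phi$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{general} to $A:=(\phi,\lambda,H(\lambda^+))$.
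\end{proof}

Next, faithful outer models satisfy no formulas beyond those that set forcing already satisfies.
This applies, for example, to faithful class-generic extensions.

\begin{corollary}
Suppose that $W$ is a faithful outer model of $V$ which preserves the stationary subsets of $\omega_1$.
Then every $\phi\in V$ that has a model in $W$ is ssp-consistent in $V$.
\end{corollary}
\begin{proof}
Combine Lemma \ref{easy} with the proof of Theorem \ref{main}.
\end{proof}

Finally, let $\mathcal M$ be a transitive structure with at most $\omega_1$ relations, and let $\chi$ be a $\Sigma_1$ formula in the language with a predicate for $\NS$.
We say that $\chi(\mathcal M)$ \emph{reflects} iff there are a transitive $\bar{\mathcal M}$ of size at most $\omega_1$ and an elementary embedding $\bar{\mathcal M}\to\mathcal M$ such that $\chi(\bar{\mathcal M})$ holds.
It is known that $\MM^{++}$ holds if and only if every such $\chi(\mathcal M)$ that can be forced by an ssp poset reflects.\footnote{See \cite[Theorem 1.3]{CS} and \cite[Section 2.1]{SY}.}

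\begin{corollary}\label{MM}
The following are equivalent.
\begin{parts}
\item $\MM^{++}$ holds.

\item Suppose that $\mathcal M$ and $\chi$ are as above, and let $\mu:=|\mathcal M|+2^{\omega_1}$.
If for every operator $F$ at $\mu$, some $F$-closed ssp model satisfies $\chi(\mathcal M)$, then $\chi(\mathcal M)$ reflects.
\end{parts}
\end{corollary}
\begin{proof}
Apply Theorem \ref{general} to $A:=(\mathcal M,\omega_1,\mathcal P(\omega_1),\NS)$, as in the proof of Theorem \ref{main}.
It shows that the hypothesis in (b) holds exactly when $\chi(\mathcal M)$ can be forced by an ssp poset.
\end{proof}

Kasum and Veli\v ckovi\'c also treat proper and semiproper consistency.
Theorem \ref{main} characterizes semiproper consistency whenever all ssp posets are semiproper, as is the case under $\MM$.
Our method does not settle the proper case, since properness cannot be verified in a rank fixed in advance.

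\end{document}
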